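\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\def\leq{\leqslant}
\def\geq{\geqslant}
\def\ra{\rightarrow}
\def\sq{\rightsquigarrow}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Sq}{\mathrm{Sq}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\CP}{\mathbb{CP}}

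\begin{document}
\title{$E_n$-algebras of cochains and homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Mandell, the $E_\infty$-algebra of integral cochains determines a nilpotent space of finite type. We prove that the underlying $E_n$-algebra already determines a simply connected finite complex of dimension at most $n+1$, and that this bound is optimal for every $n\geq 19$. Over $\Fb_p$, we prove that $E_n$-morphisms of cochain algebras correspond bijectively to $p$-adic homotopy classes of maps in dimensions less than $n$. The proofs rest on a strong vanishing property of $E_n$-homology with coefficients, which holds for the mod $p$ cochains of an $(n-1)$-type.
\end{abstract}

\maketitle

\section*{Introduction}

The singular cochains $C^*X$ of a space form an algebra over the Barratt-Eccles operad \cite{BF04}. They therefore carry an $E_n$-algebra structure for every $n$, starting with the cup product for $n=1$. One purpose of $E_n$-homology is to extract topological information from these structures. Fresse showed in \cite{Fre11} that $E_n$-homology is computed by an $n$-fold bar complex, which in the case of $C^*X$ gives the cohomology of $\Omega^nX$ under suitable finiteness and completeness assumptions. Fresse and Ziegenhagen \cite{FZ} gave a version with coefficients for commutative algebras. In this paper, we address the underlying question: how much of a space does its $E_n$-algebra of cochains remember?

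For $n=\infty$ the answer is due to Mandell. Nilpotent spaces of finite type are determined by their integral $E_\infty$-cochains \cite{Ma06}, and their $p$-adic homotopy theory embeds in that of $E_\infty$-algebras over $\Fb_p$ \cite{Ma01}. Rationally, the $E_1$-structure suffices to determine the homotopy type, by a theorem of Campos, Petersen, Robert-Nicoud and Wierstra \cite{CPRW}. Integrally, no fixed finite $n$ suffices, because the cochains of an $n$-fold suspension form a trivial $E_n$-algebra (Heuts-Land \cite{HL}). In the positive direction, Rivera and Zeinalian \cite{RZ21} recover the fundamental group from the $E_2$-coalgebra of chains, taken up to a finer notion of equivalence.

We prove that a finite complex is determined by a finite amount of commutativity, and we find the exact amount. For simply connected finite complexes $X$ and $Y$ with $\dim X\leq n+1$, our result reads
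\begin{equation*}
C^*X\simeq C^*Y\ \text{as $E_n$-algebras}\quad\Longleftrightarrow\quad X\simeq Y
\end{equation*}
(see Theorem~\ref{main}). For $n\geq 19$ this statement fails in dimension $n+2$ (see Theorem~\ref{optimal}). The result does not follow from the connectivity of the map $E_n\ra E_\infty$. Indeed, on cochains of dimension $d$, operations of arity $r$ can act non-trivially in degrees up to $rd$, and $r$ is unbounded.

Our starting point is that the mod $p$ cochains of a nilpotent $(n-1)$-type have no $E_n$-homology, with any symmetric coefficients. We show that a strong form of this property forces $E_n$-morphisms to be $E_\infty$-morphisms. For $n=1$, statements of this kind are known for separable algebras (see Ramzi \cite{Ra}). The rest of the Postnikov tower is controlled by a degree count in the iterated bar complex. To pass to integer coefficients, we follow the arithmetic square method of \cite{Ma06}. There is no rigidity in the rational corner of the square, and we use the formality of $E_n$-operads in its place. Finally, Mandell observed that integral cochain algebras have $E_\infty$-morphisms which do not come from maps of spaces. We use such a morphism for the circle to construct our examples in dimension $n+2$.

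\subsection*{Plan}
The first section contains the statements. The second section deals with the rigidity of $E_n$-morphisms and with the $p$-adic theorem, and the third section with the integral theorems. The fourth section is devoted to the optimality of the bound.

\subsection*{Conventions}
We fix an integer $n\geq 2$. We work in $\infty$-categories \cite{HA}, so that all tensor products, limits and colimits are derived. For $0\leq m\leq\infty$ and a commutative ring or $E_\infty$-algebra $k$, we write $\Alg_m(k)$ for the $\infty$-category of unital $E_m$-algebras in $k$-modules. When $k$ is a ring, its equivalences correspond to zigzags of quasiisomorphisms of algebras over a $\Sigma_*$-cofibrant $E_m$-operad. We write $K\otimes A$ for the tensor of an $E_\infty$-algebra $A$ with a space $K$, formed in $\Alg_\infty(k)$.

A space has finite type if it is equivalent to a connected CW complex with finite skeleta. We write $P_mY$ for the Postnikov sections of $Y$, and we call $Y$ an $m$-type if $Y\simeq P_mY$. A map is $m$-connected if its fibers are $(m-1)$-connected. We write $Y^\wedge_p$ for the $p$-completion of a nilpotent space \cite{BK72}, and we set $\widehat{Y}=\prod_pY^\wedge_p$. Cochains have integer coefficients unless we specify otherwise.

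\section{The results}

Our main result is the following classification theorem.

\begin{thm}\label{main}
Let $X$ and $Y$ be simply connected spaces of finite type such that $C^*X$ and $C^*Y$ are equivalent as $E_n$-algebras. Then $P_nX\simeq P_nY$. If moreover $X$ is a CW complex of dimension at most $n+1$, then $X\simeq Y$.

For nilpotent spaces of finite type, the same statements hold with $P_{n-1}$ in place of $P_n$ and with dimension $n$ in place of $n+1$.
\end{thm}

We deduce it from a realization theorem for morphisms.

\begin{thm}\label{realization}
Let $Y$ be a nilpotent space of finite type. Set $d=n+1$ if $Y$ is simply connected and $d=n$ otherwise. If $X$ is a CW complex of finite type and of dimension at most $d$, then every morphism of $E_n$-algebras $C^*Y\ra C^*X$ is chain homotopic to the morphism induced by a map $X\ra Y$.
\end{thm}

In the simply connected case, the dimension bound cannot be improved in either theorem.

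\begin{thm}\label{optimal}
For every $n\geq19$, there are simply connected finite complexes $X$ and $X'$ of dimension $n+2$ such that $C^*X\simeq C^*X'$ as $E_n$-algebras, but $X\not\simeq X'$.
\end{thm}

We make no claim of optimality for $n<19$, nor for spaces which are not simply connected.

Over $\Fb_p$ we can describe the morphisms themselves. We first introduce the space which represents them.

\begin{defn}
For $A\in\Alg_\infty(k)$, the space of $E_m$-points of $A$ is $Q_m(A)=\Map_{\Alg_m(k)}(A,k)$. For a space of finite type $Y$ and a commutative ring $k$, we set
\begin{equation*}
Q^k_mY=Q_m(C^*(Y;k))=\Map_{\Alg_m(\ZZ)}(C^*Y,k).
\end{equation*}
\end{defn}

We have natural maps $Y\ra Q^k_\infty Y\ra Q^k_mY\ra Q^k_0Y$. Their composite induces the Hurewicz homomorphism $\pi_iY\ra\pi_iQ^k_0Y=\widetilde H_i(Y;k)$. Since $C^*(X;k)$ is the limit of the constant diagram $k$ on $X$, we have
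\begin{equation}\label{eq:maps}
\Map_{\Alg_m(k)}(C^*(Y;k),C^*(X;k))\simeq\Map(X,Q^k_mY).
\end{equation}

\begin{thm}\label{padic}
Let $k=\Fb_p$. Let $Y$ be a nilpotent space of finite type and let $F$ be the fiber of $Y\ra P_{n-1}Y$. There is a fiber sequence
\begin{equation*}
Q^k_nF\ra Q^k_nY\ra(P_{n-1}Y)^\wedge_p
\end{equation*}
in which $Q^k_nF$ is $(n-1)$-connected. The map
\begin{equation*}
\Map(X,Y^\wedge_p)\ra\Map_{\Alg_n(k)}(C^*(Y;k),C^*(X;k))
\end{equation*}
is bijective on $\pi_0$ when $\dim X<n$, and it is an equivalence for all $X$ when $Y$ is an $(n-1)$-type. It is not surjective on $\pi_0$ for $X=Y=S^n$.
\end{thm}

\section{From $E_n$-homology to Postnikov sections}

\subsection*{Reminder on cochain algebras}

We use the following results.
\begin{enumerate}
\item[(A)] (\cite{Ma01}) For $Y$ nilpotent of finite type, the map $Y\ra Q^{\Fb_p}_\infty Y$ is a $p$-completion.
\item[(B)] (\cite{Dw74}) Let $F\ra Y\ra P$ be a fiber sequence of spaces of finite type such that $\pi_1P$ acts nilpotently on $H_*F$. Then $C^*Y\otimes_{C^*P}\ZZ\simeq C^*F$.
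\item[(C)] (\cite[\S\S1.1, 2.6]{Lu11}) Call a space $p$-finite if it has finitely many components and finitely many non-zero homotopy groups, all of which are finite $p$-groups. If $P$ is $p$-finite and $K$ is a finite complex, then $K\otimes C^*(P;\FF_p)\simeq C^*(\Map(K,P);\FF_p)$.
\end{enumerate}

We also need a second description of the spaces $Q_m(A)$. Consider the forgetful functor
\begin{equation*}
G_m\colon\Alg_m(A)\ra\Alg_m(k)_{A/}.
\end{equation*}
Its source and target both map to $\Alg_m(k)$, and the fiber of the target over $k$ is $Q_m(A)$.

\begin{lemma}\label{fiber}
Let $A\in\Alg_\infty(k)$ and $0\leq m<\infty$. On fibers over $k$, the functor $G_m$ induces the forgetful map $Q_{m+1}(A)\ra Q_m(A)$. If $A$ is augmented, then $\Omega Q_{m+1}(A)\simeq Q_m(k\otimes_Ak)$.
\end{lemma}

\begin{proof}
By additivity \cite[5.1.2.2]{HA}, a point of $Q_{m+1}(A)$ is a morphism from $A$ to the unit among associative algebras in the symmetric monoidal $\infty$-category $\Alg_m(k)$. Such a morphism amounts to an $A$-module structure on the unit, and the $A$-modules in $\Alg_m(k)$ are the objects of $\Alg_m(A)$. This proves the first assertion. Since $k$ is initial in $\Alg_m(k)$, the loop space of the fiber is the space of all endomorphisms of $k$ in $\Alg_m(A)$. By adjunction, this space is $Q_m(k\otimes_Ak)$.
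\end{proof}

Thus $\Omega^nQ_n(A)$ is described by the dual of the $n$-fold bar construction of $A$. The point of this section is to determine the homotopy groups of $Q_n(A)$ in degrees less than $n$.

\subsection*{The rigidity of $E_n$-points}

\begin{defn}
An algebra $A\in\Alg_\infty(k)$ is $n$-separable if the fold map $S^{n-1}\otimes A\ra A$ is the localization at a set of elements of $H_0(S^{n-1}\otimes A)$.
\end{defn}

For such an algebra we have $S^n\otimes A\simeq A\otimes_{S^{n-1}\otimes A}A\simeq A$. Hence $A$ is $m$-separable for all $m\geq n$. Up to a shift, the cofiber of $A\ra S^n\otimes A$ computes the $E_n$-homology of $A$ with coefficients in $A$ (see \cite{Fra13}). So the $E_n$-homology of an $n$-separable algebra vanishes with coefficients in every symmetric bimodule. Letting $m$ tend to infinity, we see that its $E_\infty$-cotangent complex vanishes too.

\begin{proposition}\label{rigidity}
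Let $k$ be a commutative ring and let $A\in\Alg_\infty(k)$ be $n$-separable.
\begin{enumerate}
\item The map $Q_\infty(A)\ra Q_n(A)$ is an equivalence.
\item For a morphism $A\ra A'$ in $\Alg_\infty(k)$, the fiber of $Q_n(A')\ra Q_n(A)$ over an augmentation of $A$ is $Q_n(A'\otimes_Ak)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal M$ be the $\infty$-category of representations of the $E_n$-algebra $A$. It is a presentable $E_n$-monoidal $\infty$-category with unit $A$, and its $E_n$-algebras form $\Alg_n(k)_{A/}$ \cite[3.4.4.2, 3.4.1.7]{HA}. It is also the $\infty$-category of left modules over the enveloping algebra of $A$. By \cite[\S3]{Fra13}, this algebra is the factorization homology of $A$ over $S^{n-1}$, which is $U=S^{n-1}\otimes A$.

The functor $G_n$ is obtained by taking $E_n$-algebras in the lax $E_n$-monoidal forgetful functor $\Mod(A)\ra\mathcal M$, which is restriction along $U\ra A$. This functor preserves colimits and the unit, and $\Mod(A)$ is generated by the unit under colimits and shifts. It is therefore $E_n$-monoidal. Write $A=U[\mathcal S^{-1}]$. The functor is then fully faithful, and its image consists of the modules on which $\mathcal S$ acts invertibly. Hence $G_n$ is fully faithful, and its image consists of the algebras under $A$ on which $\mathcal S$ acts invertibly.

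Let $f\colon A\ra k$ be an $E_n$-point. It makes $k$ a $U$-module, and $f$ is $U$-linear. An element $s\in\mathcal S$ acts on $H_0(k)=k$ by a scalar $c$. There is $a\in H_0(A)$ with $sa=1$, whence $1=f(sa)=cf(a)$. So $c$ is invertible and $f$ lies in the image of $G_n$. Lemma~\ref{fiber} now gives $Q_{n+1}(A)\simeq Q_n(A)$. The argument applies to every $m\geq n$, and $Q_\infty(A)=\lim_mQ_m(A)$. This proves (1).

The fiber in (2) is the space of morphisms $A'\ra k$ in $\Alg_n(k)_{A/}$. As $G_n$ is fully faithful, we can compute it in $\Alg_n(A)$, where it is $Q_n(A'\otimes_Ak)$ by adjunction.
\end{proof}

\begin{proposition}\label{separable}
Let $P$ be a nilpotent $(n-1)$-type of finite type, and let $k$ be a commutative ring in which the prime $p$ is nilpotent. Then $C^*(P;k)$ is $n$-separable.
\end{proposition}

\begin{proof}
Assume first that $P$ is $p$-finite. Statement (C) holds over $k$, because it can be checked modulo $p$ and is stable under extension of scalars. The fold map is then the restriction along the inclusion of constant maps $P\ra\Map(S^{n-1},P)$. As $P$ is an $(n-1)$-type, the evaluation $\Map(S^{n-1},P)\ra P$ is a covering with fiber $\pi_{n-1}P$, and the constant maps form a connected component. So the fold map is the localization at an idempotent.

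In general, the stages of the Bousfield-Kan tower of $P$ have finite $p$-groups as homotopy groups. These towers of groups have limit $\pi_iP^\wedge_p$, and so they are pro-trivial for $i\geq n$. By truncating the stages, we get a tower of $p$-finite $(n-1)$-types $P^{(s)}$ such that $C^*(P;k)\simeq\colim_sC^*(P^{(s)};k)$ (see \cite[III.6, VI.5]{BK72}). A filtered colimit of $n$-separable algebras is $n$-separable.
\end{proof}

\subsection*{The $E_n$-points of highly connected spaces}

\begin{lemma}\label{connected}
Let $F$ be an $(n-1)$-connected space of finite type and let $k$ be any commutative ring. Then $Q^k_nF$ is $(n-1)$-connected, and the map $\pi_nQ^k_nF\ra H_n(F;k)$ is surjective.
\end{lemma}

\begin{proof}
The space $Q^k_nF$ is the space of morphisms of non-unital $E_n$-algebras $\bar A\ra k$, where $\bar A$ is a degreewise free model of the reduced cochains of $F$. We compute it with the operadic bar resolution $B(E_n,E_n,\bar A)$, as in \cite[\S3]{FZ}. This algebra is quasifree on the sum of the complexes
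\begin{equation*}
C_r=B(I,E_n,I)(r)\otimes_{\Sigma_r}\bar A^{\otimes r},\qquad r\geq1,
\end{equation*}
and its twisting differential sends $C_r$ to the subalgebra generated by $C_1,\dots,C_{r-1}$. Hence $Q^k_nF$ is the limit of a tower of spaces $Z_r$, where $Z_1=Q^k_0F$ and $Z_r$ is the fiber of a map from $Z_{r-1}$ to the mapping space of complexes $\Map(\Sigma^{-1}C_r,k)$.

By \cite[8.21]{Fre11}, the desuspended $n$-fold bar module is a cofibrant replacement of the right $E_n$-module $I$, and so is $B(I,E_n,E_n)$. Their indecomposables are therefore equivariantly homotopy equivalent. In the $n$-fold bar module, the indecomposables of arity $r$ are spanned by the labeled $n$-level trees with $r$ leaves, and a tree with $e$ edges has degree $e-n\leq nr-n$. On the other hand, $\bar A$ is homotopy equivalent to a free complex concentrated in homological degrees $\leq-n$. So $C_r$ is equivalent to a free complex concentrated in homological degrees $\leq-n$, and $\Map(\Sigma^{-1}C_r,k)$ is $n$-connected.

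It follows that each $Z_r$ is $(n-1)$-connected and that each map $\pi_nZ_r\ra\pi_nZ_{r-1}$ is surjective. We conclude by the Milnor exact sequence.
\end{proof}

\subsection*{The proof of the $p$-adic theorem}

\begin{proof}[Proof of Theorem~\ref{padic}]
Let $P=P_{n-1}Y$. Propositions~\ref{rigidity} and~\ref{separable}, together with (A), give $Q^k_nP\simeq P^\wedge_p$. Together with (B), they identify the fiber of $Q^k_nY\ra Q^k_nP$ with $Q^k_nF$, which is $(n-1)$-connected by Lemma~\ref{connected}. The spaces $Y^\wedge_p=Q^k_\infty Y$ and $Q^k_nY$ thus have compatible $n$-connected maps to $P^\wedge_p$, which are equivalences if $Y=P$. The two positive assertions now follow from \eqref{eq:maps}. For $X=Y=S^n$, Lemma~\ref{connected} shows that every element of $k$ is the degree of an $E_n$-morphism, whereas maps of spaces have their degree in $\FF_p$.
\end{proof}

\section{From $p$-adic to integral homotopy types}

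\subsection*{Reminder on Witt vector coefficients}

We set $\Ad=\Zh\otimes\QQ$ and $\WW=\prod_pW(\Fb_p)$. The group $\ZZ$ acts on $\WW$ through the Frobenius, and $\WW^{h\ZZ}\simeq\Zh$. The equivariant inclusion $\Zh\ra\WW$ therefore induces a morphism of $E_\infty$-algebras
\begin{equation}\label{eq:zeta}
\widehat\zeta\colon C^*(S^1;\Zh)=\Zh^{h\ZZ}\ra\WW^{h\ZZ}\simeq\Zh.
\end{equation}
After composition with $\Zh\ra\WW$, this morphism is homotopic to the evaluation at the base point, by construction. The same holds after composition with $\Zh\ra\Ad$. Indeed, $C^*(S^1;\QQ)$ is free on one generator, so that $Q^{\Ad}_\infty S^1=K(\Ad,1)$ is connected.

Let $P$ be a nilpotent $(n-1)$-type of finite type. The map $P\ra\widehat P$ induces an equivalence on cochains with coefficients in $\Zh$, which gives a map $j\colon\widehat P\ra Q^{\Zh}_\infty P$. We write $L$ for the free loop space functor and $\ev$ for the evaluation of loops at the base point. The $E_\infty$-part of the next lemma is due to Mandell \cite{Ma06}. We include the argument because we need its explicit form.

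\begin{lemma}\label{witt}
We have equivalences $L\widehat P\simeq Q^{\Zh}_\infty P\simeq Q^{\Zh}_nP$. The first one becomes homotopic to $j\circ\ev$ after composition with the map to $Q^{\WW}_\infty P$, and also after composition with the map to $Q^{\Ad}_\infty P$.
\end{lemma}

\begin{proof}
The second equivalence follows from Propositions~\ref{rigidity} and~\ref{separable}, by taking the limit over the rings $\ZZ/p^r$ and the product over $p$.

The cotangent complex of $C^*(P;\FF_p)$ vanishes, so that $E_\infty$-points lift uniquely along the square-zero extensions $W_{r+1}(\Fb_p)\ra W_r(\Fb_p)$. By (A), the composite of $j$ with $Q^{\Zh}_\infty P\ra Q^{\WW}_\infty P$ is thus an equivalence. It is equivariant for the trivial action of $\ZZ$ on $\widehat P$. On homotopy fixed points we get the equivalence
\begin{equation*}
L\widehat P\xrightarrow{Lj}LQ^{\Zh}_\infty P=\Map_{\Alg_\infty(\ZZ)}(C^*P,C^*(S^1;\Zh))\xrightarrow{\widehat\zeta}Q^{\Zh}_\infty P.
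\end{equation*}
The last assertion follows from the two properties of $\widehat\zeta$ noted above.
\end{proof}

\subsection*{The retraction onto an $(n-1)$-type}

Rational cochain algebras are not $n$-separable in general. We use the following substitute.

\begin{lemma}\label{rational}
For $Y$ of finite type and $R$ a commutative $\QQ$-algebra, the map $Q^R_\infty Y\ra Q^R_nY$ has a retraction $\rho$, and both $\rho$ and the retracting homotopy are natural in $R$.
\end{lemma}

\begin{proof}
We choose a base point and regard both sides as spaces of non-unital morphisms from the reduced rational cochains of $Y$ to $R$. The operad $E_n$ is formal over $\QQ$ (see \cite{Ko99,LV14}, and \cite{GNPR} for the descent to $\QQ$). As $n\geq2$, the degree zero part of its homology is the commutative operad $\mathcal{C}om$. So the morphism $E_n\ra\mathcal{C}om$ has a section up to homotopy over $\QQ$. Restriction along this section defines $\rho$.
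\end{proof}

\begin{proposition}\label{truncated}
Let $P$ be a nilpotent $(n-1)$-type of finite type and let $X$ be a space of finite type. For every map $f\colon X\ra Q^{\ZZ}_nP$ there is a map $g\colon X\ra P$ such that $f$ and $g$ are homotopic as maps to $Q^{\ZZ}_0P$.
\end{proposition}

\begin{proof}
We have the arithmetic square decomposition
\begin{equation}\label{eq:square}
P\simeq\widehat P\times_{Q^{\Ad}_\infty P}Q^{\QQ}_\infty P.
\end{equation}
Indeed, all four functors preserve the principal fibrations of a refined Postnikov tower, by (B) and \cite[VI]{BK72}. This reduces the claim to the case of $K(\pi,m)$ with $\pi$ finitely generated abelian. In that case the rational cochains are free on $\mathrm{Hom}(\pi,\QQ)$, and the claim follows from the exact sequence $0\ra\pi\ra(\pi\otimes\Zh)\oplus(\pi\otimes\QQ)\ra\pi\otimes\Ad\ra0$.

We consider the maps
\begin{equation*}
\widehat g\colon X\xrightarrow{f}Q^{\Zh}_nP\simeq L\widehat P\xrightarrow{\ev}\widehat P
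\qquad\text{and}\qquad
g_0\colon X\xrightarrow{f}Q^{\QQ}_nP\xrightarrow{\rho}Q^{\QQ}_\infty P.
\end{equation*}
By Lemma~\ref{witt}, the maps $f$ and $j\widehat g$ are homotopic in $Q^{\Ad}_nP$. By applying $\rho$, we see that $g_0$ and $j\widehat g$ are homotopic in $Q^{\Ad}_\infty P$. Hence \eqref{eq:square} gives a map $g\colon X\ra P$ which lifts $\widehat g$.

By Lemma~\ref{witt} again, $f$ and $g$ are homotopic in $Q^{\WW}_nP$, and therefore in $Q^{\WW}_0P$. The map $[X,Q^{\ZZ}_0P]\ra[X,Q^{\WW}_0P]$ is identified with
\begin{equation*}
\prod_{i>0}H^i(X;H_iP)\ra\prod_{i>0}H^i(X;H_iP)\otimes\WW.
\end{equation*}
It is injective because $\WW$ is faithfully flat over $\ZZ$.
\end{proof}

\subsection*{The proof of the classification results}

\begin{proof}[Proof of Theorem~\ref{realization}]
By \eqref{eq:maps}, our morphism is a map $f\colon X\ra Q^{\ZZ}_nY$. Let $P=P_{n-1}Y$. Proposition~\ref{truncated} shows that the image of $f$ in $Q^{\ZZ}_0Y$ lifts to the pullback
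\begin{equation*}
Y'=P\times_{Q^{\ZZ}_0P}Q^{\ZZ}_0Y.
\end{equation*}
It is enough to prove that $Y\ra Y'$ is $d$-connected, for this lift then lifts further to $Y$.

Let $F$ be the fiber of $Y\ra P$. On the homotopy groups of the fibers over $P$, the map $Y\ra Y'$ induces the relative Hurewicz homomorphisms
\begin{equation*}
\pi_iF=\pi_{i+1}(P,Y)\ra H_{i+1}(P,Y).
\end{equation*}
Both sides vanish for $i<n$, and the homomorphism is surjective for $i=n$. If $Y$ is simply connected, then it is bijective for $i=n$ and surjective for $i=n+1$. The last point holds because $\pi_{n+1}F\ra H_{n+1}F$ is surjective, and so is $H_{n+1}F\ra H_{n+2}(P,Y)$ by the Serre spectral sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $f\colon C^*Y\ra C^*X$ be an equivalence of $E_n$-algebras. If $\dim X\leq d$, Theorem~\ref{realization} gives a homology equivalence $X\ra Y$, which is an equivalence since both spaces are nilpotent \cite{Dr71}.

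If the spaces are simply connected and $X$ has arbitrary dimension, we apply Theorem~\ref{realization} to a finite $(n+1)$-skeleton of $X$. The resulting map to $Y$ is bijective on $H_i$ for $i\leq n$ and surjective on $H_{n+1}$. It is therefore $(n+1)$-connected, and $P_nX\simeq P_nY$. In the nilpotent case, Proposition~\ref{truncated} gives a map $X\ra P_{n-1}Y$ which is bijective on $H_i$ for $i<n$ and surjective on $H_n$. By \cite{Dr71}, it is bijective on $\pi_i$ for $i<n$.
\end{proof}

\section{From an exotic point of the circle to the optimal bound}

In this section we assume $n\geq19$ and we write $Q=Q^{\ZZ}_n$. An \emph{algebraic map} $X\sq Y$ is a morphism of $E_n$-algebras $C^*Y\ra C^*X$, or equivalently a map $X\ra QY$. Algebraic maps can be composed, they act on homology, and they can be constructed cell by cell on the source. We write $\eta$ and $\nu$ for the Hopf maps. Recall that $\nu$ has stable order $24$ and that $\eta^3=12\nu$.

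Our examples are modeled on the two-cell complexes $S^{n-2}\cup_\nu e^{n+2}$ and $S^{n-2}\cup_{13\nu}e^{n+2}$, which are equivalent at each prime but not integrally (see \cite{Mo73}). We add cells in such a way that an algebraic map can multiply the attaching map by $13$, while an actual map still cannot.

\subsection*{The exotic point}

The morphism $\widehat\zeta$ of \eqref{eq:zeta} is homotopic over $\Ad$ to the evaluation at the base point. Since $\ZZ=\Zh\times_{\Ad}\QQ$, it lifts to a morphism of $E_\infty$-algebras $\zeta\colon C^*S^1\ra\ZZ$. By the K\"unneth formula, we get algebraic maps $\id\times\zeta\colon X\sq X\times S^1$, natural in the finite complex $X$.

Let $W\ra S^2$ be the fiberwise one-point compactification of the non-trivial vector bundle of rank $n-1$, and let $W'$ be the fiberwise suspension of $W$. By naturality we get a fiberwise pointed algebraic map
\begin{equation*}
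\zeta_W\colon W\sq W\times S^1\xrightarrow{q}W',
\end{equation*}
where $q$ is the quotient map. It is a section of a fibration over $S^2$ with fiber $\Omega^{n-1}QS^n$. This fiber is connected by Lemma~\ref{connected}. Up to homotopy, $\zeta_W$ is therefore obtained from the fiberwise constant map by adding an element
\begin{equation*}
\lambda\in\pi_2\Omega^{n-1}QS^n=\pi_{n+1}QS^n
\end{equation*}
on the top cell of $W$. This step uses that we work with $E_n$-algebras rather than $E_{n+1}$-algebras. Let $C\eta=S^n\cup_\eta e^{n+2}$.

\begin{lemma}\label{odd}
The element $\lambda$ extends to an algebraic map of pairs $(D^{n+2},S^{n+1})\sq(C\eta,S^n)$ of odd degree.
\end{lemma}

\begin{proof}
We have $\pi_nC\eta=\ZZ$ and $\pi_{n+1}C\eta=0$. Hence $\Omega^{n-1}C\eta\simeq S^1\times H$, where $H$ is $2$-connected. By Lemma~\ref{fiber} and (B), we have
\begin{equation*}
\Omega^nQC\eta\simeq Q_0\bigl((\ZZ\otimes_{C^*S^1}\ZZ)\otimes C^*\Omega H\bigr).
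\end{equation*}
The first tensor factor is a free abelian group in degree zero, and $H_1(\Omega H)=0$. So $\pi_{n+1}QC\eta=0$, and $\lambda$ has an extension of some degree $m$.

Let $D\simeq S^2$ be the fiberwise cone on $W$, and let $A=C^*W'\times_{C^*W}C^*D$ be the pullback along $\zeta_W$. Let $a$ be the generator of $H^2(S^2;\FF_2)$. We compute the operation
\begin{equation*}
\Sq^2+a\colon H^n(A\otimes\FF_2)\ra H^{n+2}(A\otimes\FF_2)
\end{equation*}
in two ways. It only depends on the $E_n$-structure, since $\Sq^2v=v\cup_{n-2}v$ in degree $n$.

First, $A$ is the sum of $C^*S^2$ and of the ideal $C^*(W,S^2)\otimes J$, where the non-unital $E_\infty$-algebra $J$ is the fiber of $\zeta\colon\widetilde C^*S^1\ra\ZZ$. By \eqref{eq:zeta}, $J\otimes\FF_2$ is the fiber of the map of group cochains $\widetilde C^*(\ZZ;\FF_2)\ra C^*(\ZZ;\Fb_2)$. Its cohomology is concentrated in degree one. It has a basis $v=(\theta,\omega)$, $v'=(0,1)$, where $\theta$ is the non-zero homomorphism $\ZZ\ra\FF_2$ and $\omega\in\Fb_2$ satisfies $\omega^2+\omega=1$. On cosimplicial commutative $\FF_2$-algebras, $\Sq^0$ is induced by the Frobenius (see \cite[\S7]{May70}). Hence $\Sq^0v=(\theta,\omega^2)=v+v'$. The Thom class $u\in H^{n-1}(W,S^2;\FF_2)$ satisfies $\Sq^2u=au$, and the Cartan formula gives
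\begin{equation*}
(\Sq^2+a)(u\otimes v)=au\otimes(\Sq^0v+v)=au\otimes v'\neq0.
\end{equation*}

Second, consider the space $Z=(W'\cup_{S^2}W')\cup_{S^n}C\eta$, where $C\eta$ is attached along a fiber of the first copy of $W'$. Attaching $D$ to $W'$ along the fiberwise constant map gives $W'\cup_{S^2}W'$. Attaching it along $\zeta_W$ changes the attaching map of the top cell of $D$ by $\pm\lambda$. The extension of $\lambda$ therefore defines a morphism of $E_n$-algebras $C^*Z\ra A$. This morphism is bijective on $H^2$ and $H^n$, and it sends the class $c$ dual to the top cell of $C\eta$ to a multiple of $m$. The image of $\Sq^2+a$ on $H^n(Z;\FF_2)$ is spanned by $c$. If $m$ were even, then $\Sq^2+a$ would vanish on $H^n(A\otimes\FF_2)$, which contradicts the first computation.
\end{proof}

\subsection*{The construction of the complexes}

Let $B=\CP^2\cup e^3$, where the $3$-cell is attached to $S^2=\CP^1$ by a map of degree $2$. Let $\xi$ be an oriented vector bundle of rank $n-7$ on $B$ which is non-trivial on $S^2$. Such a bundle is obtained by stabilizing the canonical line bundle and extending it over the $3$-cell. Let $S^\xi\ra B$ be its fiberwise one-point compactification. We form the space
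\begin{equation*}
\bigl((B\times S^7)\vee_B(B\times S^8)\vee_BS^\xi\bigr)\vee S^{n-2},
\end{equation*}
where $\vee_B$ is the fiberwise wedge. Let $s\in\pi_7$, $s'\in\pi_8$ and $t\in\pi_{n-7}$ be the classes of the three fibers, and let $\iota\in\pi_{n-2}$ be the class of the last sphere. We attach an $(n+1)$-cell along $[s',t]-\iota\eta^2$, and we call the resulting complex $V$.

Let $N=S^7\times S^\xi|_{S^2}$. It has cells in dimensions $0,2,7,9,n-7,n-5,n,n+2$. Its $(n-1)$-skeleton lies in $V$, and its last two cells come from attaching the cone $D$ along the fiberwise Whitehead product $\alpha\colon W\ra V$. Since $\xi$ has a trivial summand, we can take $\alpha$ fiberwise pointed. Let $X_0=V\cup e^n$ be obtained by attaching the $n$-cell of $N$, and let $\beta_1\in\pi_{n+1}X_0$ be the attaching map of the top cell of $N$.

The complex $X_0$ contains the $(n+1)$-skeleton of $S^7\times S^\xi$. The $(n+3)$-cell of this product is attached with degree $2$ to the top cell of $N$, and so $2\beta_1=0$. We set $\beta=\beta_1+\iota\nu$. In $\pi_{n+1}X_0$ we then have
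\begin{equation}\label{eq:beta}
24\beta=0\qquad\text{and}\qquad12\beta=\iota\eta^3=[s',t]\eta.
\end{equation}

\begin{defn}
We set $X=X_0\cup_\beta e^{n+2}$ and $X'=X_0\cup_{13\beta}e^{n+2}$.
\end{defn}

These are simply connected finite complexes of dimension $n+2$.

\begin{proposition}\label{equivalent}
The $E_n$-algebras $C^*X$ and $C^*X'$ are equivalent.
\end{proposition}

\begin{proof}
We define a loop of pointed self-maps of $S^7\vee S^8$, based at the identity. It is constant on $S^8$, and on $S^7$ it is given by
\begin{equation*}
s\circ\pr+s'\circ q\colon S^7\wedge S^1_+\ra S^7\vee S^8,
\end{equation*}
where $\pr$ and $q$ are the projections to $S^7$ and to $S^7\wedge S^1$. We apply this loop fiberwise over $B$ and extend it by the constant loop on the rest of $V$. We get a map $\gamma\colon V\times S^1\ra V$. The algebraic map $\Psi=\gamma\circ(\id\times\zeta)\colon V\sq V$ fixes $\iota$ and induces the identity on homology.

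In the group of fiberwise pointed homotopy classes of maps on $W\wedge S^1_+$, we have
\begin{equation*}
\gamma\circ(\alpha\times\id)=\alpha\circ\pr+\bar y\circ q
\end{equation*}
for some map $\bar y$ defined on $W'$. By the bilinearity of Whitehead products, the restriction of $\bar y$ to a fiber is $y=\pm[s',t]$. The naturality of $\id\times\zeta$ gives $\Psi\alpha=\alpha+\bar y\,\zeta_W$. So $\Psi\alpha$ is homotopic to the map obtained from $\alpha$ by adding $y\lambda$ on the top cell of $W$. We use this homotopy to extend $\Psi$ over the $n$-cell of $D$. We obtain an algebraic map $\Psi\colon X_0\sq X_0$ which is bijective on homology. The top cell of $D$ is attached with degree $\pm1$ to the top cell of $W$, so that $\Psi\beta_1=\beta_1\pm y\lambda$. Hence
\begin{equation*}
\Psi(13\beta)=13\beta\pm13\,y\lambda\quad\text{in }\pi_{n+1}QX_0.
\end{equation*}

Say that an element of $\pi_{n+1}QX_0$ bounds with degree $e$ if it is the boundary of an element of $\pi_{n+2}(QX,QX_0)$ whose image in $H_{n+2}(X,X_0)=\ZZ$ is $e$. The element $\beta$ bounds with degree $1$. By \eqref{eq:beta}, the zero element bounds with degree $24$, and $y$ extends to a map $C\eta\ra X$ of degree $12$ on the top cell. By Lemma~\ref{odd}, $y\lambda$ bounds with degree $12m$ for an odd integer $m$. Since $13\pm13\cdot12m\equiv1\pmod{24}$, the element $\Psi(13\beta)$ bounds with degree $1$. Thus $\Psi$ extends to an algebraic map $X'\sq X$ of degree $1$ on the top cell, which is bijective on homology by the five lemma.
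\end{proof}

\subsection*{The proof of the optimality result}

To distinguish $X$ from $X'$, we map $X_0$ to a space with few homotopy groups. Let $R=\tau_{\leq3}\mathbb S$ be the truncated sphere spectrum. The space $BGL_1R$ is a $4$-type, and so the $J$-homomorphism defines a local system $\mathcal L$ of invertible $R$-modules on $K=P_4BSO$. We write $R^*(-;\mathcal L)$ for the twisted cohomology of spaces over $K$. Let $T_0\ra K$ be the fibration with fiber $\Omega^\infty\Sigma^8R\times\Omega^\infty\Sigma^{n-7}\mathcal L$. It carries tautological classes $\sigma\in R^8(T_0)$ and $\tau\in R^{n-7}(T_0;\mathcal L)$. Let $T\ra T_0$ be the fibration of nullhomotopies of
\begin{equation*}
\eta^2\sigma\tau\in R^{n-1}(T_0;\mathcal L).
\end{equation*}
Its fiber is $\Omega^\infty\Sigma^{n-2}R$, and $T_0$ is an $(n-4)$-type. So $\pi_{n-2}T=\ZZ$, with generator $\kappa$, and $\kappa\nu\in\pi_{n+1}T$ has order $24$. Since $\eta^2$ is torsion, $\kappa$ has non-zero image in rational homology. By construction, the Whitehead product of the generators of $\pi_8T$ and $\pi_{n-7}T$ is $\kappa\eta^2$.

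There is a map $\phi_0\colon X_0\ra T$ which is non-zero on $\pi_2$ and sends $\iota$ to $\kappa$. To define it, we project the factor $S^7$ away. On $(B\times S^8)\vee_BS^\xi$ we use the bundle $\xi$ and the two Thom classes, whose product is canonically null. The resulting map extends over the $(n+1)$-cell by the above Whitehead product relation.

\begin{lemma}\label{test}
Every map $\phi\colon X_0\ra T$ which is non-zero on $\pi_2$ satisfies $\phi\beta_1=0$.
\end{lemma}

\begin{proof}
Let $N_0\subset X_0$ be the $(n+1)$-skeleton of $N$. We have to extend $\phi|_{N_0}$ over $N$. Its projection to $T_0$ extends, since $T_0$ is an $(n-4)$-type. The resulting map $N\ra K$ is determined by its restriction to $S^2$, and so it classifies $\xi$.

The $11$-skeleton of $N$ is $S^7\times S^2$, because $n-7\geq12$. Hence $R^8(N)$ injects into $R^8(S^7\times S^2)=\pi_1R=\ZZ/2$. The non-zero element of this group does not extend over $S^7\times\CP^2$, the obstruction being $\eta^2\neq0$. But $\phi^*\sigma$ is defined on $X_0$, which contains $S^7\times\CP^2$. It follows that $\sigma$ vanishes on $N$.

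The pullback of $T\ra T_0$ to $N$ therefore has a section, and $\phi|_{N_0}$ differs from this section by an element of $R^{n-2}(N_0;\mathcal L)$. Only the $n$-cell of $N_0$ contributes to this group. So the group is generated by the restriction of $\eta^2u$, where $u\in R^n(N;\mathcal L)$ is the class of the fiberwise collapse $S^7\times S^\xi\ra S^7\wedge S^\xi$. Every element thus extends over $N$, and so does $\phi|_{N_0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{optimal}]
By Proposition~\ref{equivalent}, it remains to prove that $X'\not\simeq X$. A cellular equivalence $X'\ra X$ would restrict to a map $\psi\colon X_0\ra X_0$ which is bijective on $\pi_2$ and on $H_{n-2}(X_0)=\ZZ$. Since $\beta$ has finite order, both complexes have $H_{n+2}=\ZZ$, and so $13\psi\beta=\pm\beta$.

We apply Lemma~\ref{test} to $\phi_0$ and to $\phi_0\psi$. Rational homology shows that $\phi_0\psi\iota=\pm\kappa$. We get $\phi_0\beta=\kappa\nu$ and $\phi_0\psi\beta=\pm\kappa\nu$. Hence $13\equiv\pm1\pmod{24}$, which is false.
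\end{proof}

\begin{thebibliography}{9999999}

\bibitem[BF04]{BF04}
Clemens Berger, Benoit Fresse,
\emph{Combinatorial operad actions on cochains},
Math. Proc. Cambridge Philos. Soc. \textbf{137} 2004, 135--174.

\bibitem[BK72]{BK72}
Aldridge Bousfield, Daniel Kan,
\emph{Homotopy limits, completions and localizations},
Lecture Notes in Mathematics \textbf{304}, Springer-Verlag, Berlin (1972).

\bibitem[CPRW]{CPRW}
Ricardo Campos, Dan Petersen, Daniel Robert-Nicoud, Felix Wierstra,
\emph{Lie, associative and commutative quasi-isomorphism},
Acta Math. \textbf{233} 2024, 195--238.

\bibitem[Dr71]{Dr71}
Emmanuel Dror,
\emph{A generalization of the Whitehead theorem},
Lecture Notes in Mathematics \textbf{249}, Springer-Verlag, Berlin (1971), 13--22.

\bibitem[Dw74]{Dw74}
William Dwyer,
\emph{Strong convergence of the Eilenberg-Moore spectral sequence},
Topology \textbf{13} 1974, 255--265.

\bibitem[Fra13]{Fra13}
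John Francis,
\emph{The tangent complex and Hochschild cohomology of $\mathcal{E}_n$-rings},
Compos. Math. \textbf{149} 2013, 430--480.

\bibitem[Fre11]{Fre11}
Benoit Fresse,
\emph{Iterated bar complexes of E-infinity algebras and homology theories},
Algebr. Geom. Topol. \textbf{11} 2011, 747--838.

\bibitem[FZ]{FZ}
Benoit Fresse, Stephanie Ziegenhagen,
\emph{Iterated bar complexes and $E_n$-homology with coefficients},
arXiv preprint, 2014.

\bibitem[GNPR]{GNPR}
Francisco Guill\'en Santos, Vicente Navarro, Pere Pascual, Agust\'i Roig,
\emph{Moduli spaces and formal operads},
Duke Math. J. \textbf{129} 2005, 291--335.

\bibitem[HA]{HA}
Jacob Lurie,
\emph{Higher algebra}, 2017.

\bibitem[HL]{HL}
Gijs Heuts, Markus Land,
\emph{Formality of $E_n$-algebras and cochains on spheres},
arXiv preprint, 2024.

\bibitem[Ko99]{Ko99}
Maxim Kontsevich,
\emph{Operads and motives in deformation quantization},
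Lett. Math. Phys. \textbf{48} 1999, 35--72.

\bibitem[Lu11]{Lu11}
Jacob Lurie,
\emph{Derived algebraic geometry XIII: Rational and $p$-adic homotopy theory}, 2011.

\bibitem[LV14]{LV14}
Pascal Lambrechts, Ismar Voli\'c,
\emph{Formality of the little $N$-disks operad},
Mem. Amer. Math. Soc. \textbf{230} (1079) 2014.

\bibitem[Ma01]{Ma01}
Michael Mandell,
\emph{$E_\infty$ algebras and $p$-adic homotopy theory},
Topology \textbf{40} 2001, 43--94.

\bibitem[Ma06]{Ma06}
Michael Mandell,
\emph{Cochains and homotopy type},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{103} 2006, 213--246.

\bibitem[May70]{May70}
Jon Peter May,
\emph{A general algebraic approach to Steenrod operations},
Lecture Notes in Mathematics \textbf{168}, Springer-Verlag, Berlin (1970), 153--231.

\bibitem[Mo73]{Mo73}
Edward Molnar,
\emph{Relation between wedge cancellation and localization for complexes with two cells},
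J. Pure Appl. Algebra \textbf{3} 1973, 77--81.

\bibitem[Ra]{Ra}
Maxime Ramzi,
\emph{Separability in homotopical algebra},
arXiv preprint, 2023.

\bibitem[RZ21]{RZ21}
Manuel Rivera, Mahmoud Zeinalian,
\emph{Singular chains and the fundamental group},
Fund. Math. \textbf{253} 2021, 297--316.

\end{thebibliography}
\end{document}
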